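\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\Pois}{\operatorname{Pois}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cH}{\mathcal H}
\newcommand{\ind}{\mathbf 1}
\newcommand{\red}{\mathsf r}
\newcommand{\yel}{\mathsf y}

\title{The Connectivity Threshold of Random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
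We determine, to leading order in $k$, the density at which the solution space of random $k$-SAT stops being connected. Write the clause density as $\lambda2^k/k$, with $\lambda$ fixed and $k$ large.

\textbf{Connectivity of all solutions.}
For $\lambda<\ln2$, with high probability \emph{every} two solutions are joined by single-variable flips that keep the formula satisfied. A deterministic polynomial-time algorithm finds such a path of length $n^{1+o_k(1)}$. Connectivity was previously known only at densities $O(\ln k/k)$. For $\lambda>\ln2$ there are exponentially many components, and we determine the exponent.

\textbf{A landscape without traps.}
For $\lambda<\ln2$, every assignment can be turned into every solution without ever violating a clause that is already satisfied. At any fixed $\lambda$, the same holds for assignments and solutions that have linearly many flippable variables.

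\textbf{The onset of energy barriers.}
Linear energy barriers appear at a second threshold $\lambda_2\approx1.678$, the root of $(1+\lambda)\ee^{-\lambda}=1/2$. Between $\ln2$ and $\lambda_2$ the solution space is disconnected, but any two solutions are joined through assignments that violate $o(n)$ clauses.
\end{abstract}

\section{Introduction}

Local algorithms for a constraint satisfaction problem change one variable at a time. What they can reach is described by the \emph{solution graph}, in which two solutions are adjacent if they differ in one variable. For example, the Glauber dynamics converges to the uniform distribution from every starting solution exactly when this graph is connected. For worst-case formulas, deciding whether two given solutions are connected is PSPACE-complete~\cite{GKMP09}. For random $k$-SAT, the shape of the solution graph is the subject of a detailed physical theory~\cite{KMRTSZ07}.

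There are two ways to ask about connectivity. The first concerns \emph{typical} solutions. Let $\alpha$ be the number of clauses per variable. Solutions exist up to $\alpha\approx2^k\ln2$~\cite{AP04,DSS22}, and typical ones fall into well-separated clusters from $\alpha\approx2^k\ln k/k$ onwards~\cite{AC08}. At much lower densities, almost all solutions were shown to be connected by moves of $O(\ln n)$ variables~\cite{CMM23,CGGGHMM24}. Wang, Yin, Yu and Zhang~\cite{WYYZ26} recently proved that single-variable flips connect almost all solutions up to the clustering scale.

The second concerns \emph{all} solutions. This is the relevant question when the starting point comes from a solver or an adversary and is not a uniform sample. The only guarantee of this kind that we know of comes from the pure-literal rule, and it stops at $\alpha\sim2\ln k/k$~\cite{Mol05,Ach09}; see~\cite[Table~1]{WYYZ26}. Disconnectedness was known only from the clustering scale onwards. The two bounds differ by a factor of order $2^k$. Arguments that plant a solution cannot close this gap, because they discard a small fraction of the solutions, and that fraction still has exponentially many members. We therefore ask:
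\begin{center}
\emph{Up to what density can every solution be reached from every other?}
\end{center}

\subsection{Main results}

The answer is $(\ln2+o_k(1))2^k/k$, which is asymptotically the satisfiability threshold divided by $k$.

\paragraph{Model and conventions.}
The formula $\Phi=\Phi(k,n,m)$ has $m$ independent clauses, each on $k$ distinct uniformly chosen variables with independent fair signs. Throughout,
\[
 m=\lfloor\lambda2^kn/k\rfloor .
\]
We first fix $\lambda$ and the other constants in a statement, then take $k$ sufficiently large, and then let $n\to\infty$. ``With high probability'' refers to this last limit.

A clause \emph{forces} a variable under an assignment if that variable carries the only true literal of the clause. Under a fixed assignment, the number of clauses forcing a given variable is asymptotically $\Pois(\lambda)$. For $j\in\{1,2\}$ put
\[
 P_j=\Pr(\Pois(\lambda)\ge j),\qquad \eta_j=\ln(2P_j).
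\]
The exponent $\eta_1$ changes sign at $\lambda=\ln2$, and $\eta_2$ changes sign at $\lambda_2\approx1.678$. A \emph{path} is a sequence of assignments in which consecutive ones differ in one variable. It is \emph{satisfying} if all its assignments are solutions.

\paragraph{The connectivity threshold.}

\begin{theorem}[Connectivity threshold]\label{thm:conn}
Fix $\lambda,\delta>0$. For all sufficiently large $k$, the following hold with high probability.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\lambda<\ln2$, the solution graph of $\Phi$ is nonempty and connected. A deterministic polynomial-time algorithm joins any two solutions by a satisfying path of length at most $n^{1+\delta}$. The solution graph of every subformula of $\Phi$ is also connected.
\item If $\lambda>\ln2$, the largest component contains every solution with at least $\delta n$ unforced variables. The number of components, and the number of solutions outside the largest one, both lie between $\ee^{(\eta_1-\delta)n}$ and $\ee^{(\eta_1+\delta)n}$.
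\end{enumerate}
\end{theorem}

The statement about subformulas covers all smaller densities at once. Hence the first density at which connectivity fails to hold with high probability is
\[
 \alpha_{\rm conn}(k)=(\ln2+o_k(1))\,\frac{2^k}{k}.
\]
In particular, this is the threshold for irreducibility of the Glauber dynamics.

\paragraph{A landscape without traps.}
A path is \emph{descending} if each step flips a variable that is currently unforced. Equivalently, a clause that is satisfied at some point stays satisfied afterwards.

\begin{theorem}[Descent to a common solution]\label{thm:descent}
Fix $\lambda,p,\delta>0$. For all sufficiently large $k$, the following holds with high probability. For any two assignments $x,y\in\{0,1\}^n$, each with at least $pn$ unforced variables, there are descending paths from $x$ and from $y$ to a common solution. They have total length at most $n^{1+\delta}$ and can be found in deterministic polynomial time.
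\end{theorem}

For $\lambda<\ln2$ and small $p$, every assignment satisfies the hypothesis. Local search that allows sideways moves then has no traps, and every sublevel set of the number of violated clauses is connected.

\paragraph{The onset of energy barriers.}
The \emph{energy} $E(x)$ is the number of clauses that $x$ violates.

\begin{theorem}[Energy-barrier threshold]\label{thm:barrier}
Fix $\lambda>0$ and let $k$ be sufficiently large.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\lambda<\lambda_2$, then for every $\gamma>0$, with high probability any two assignments $x,y$ are joined by a path whose energy never exceeds $\max\{E(x),E(y)\}+\gamma n$.
\item If $\lambda>\lambda_2$, then with high probability there are two solutions such that every path between them reaches energy at least $16^{-k}n/3$.
\end{enumerate}
\end{theorem}

\paragraph{What is not proved.}
Both thresholds are located only to leading order in $k$. We prove irreducibility of the Glauber dynamics and a bound on the diameter, but no bound on the mixing time. We also do not locate the density at which the largest component stops containing almost all solutions, which is left open in~\cite{WYYZ26}.

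\subsection{Comparison with previous results}

Table~\ref{tab:comparison} lists the known density ranges. The results of~\cite{WYYZ26} and ours are complementary. Theirs reach densities larger by a factor of order $\ln k$ and exclude a $1/n$ fraction of the solutions. Ours exclude no solution below the threshold and count the exceptions above it. Solutions with atypical freezing behavior were studied by the non-rigorous cavity method, for hypergraph bicoloring, in~\cite{BDSZ16}.

\begin{table}[ht]
\centering\small
\begin{tabular}{lll}
\toprule
Source & Clause density $\alpha$ & Conclusion\\
\midrule
\multicolumn{3}{l}{\emph{Almost all solutions}}\\
\cite{CMM23} & $\le2^{k/6}$ & connected by $O_k(\ln n)$-variable moves\\
\cite{CGGGHMM24} & $\le2^{0.227k}$ & connected by $O_k(\ln n)$-variable moves\\
\cite{WYYZ26} & $\le(\ln k+\ln\ln k+O(1))2^k/k$ & connected by single flips\\
\midrule
\multicolumn{3}{l}{\emph{All solutions}}\\
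\cite{Mol05,Ach09} & $\le(2-o_k(1))\ln k/k$ & connected by single flips\\
\textbf{Theorem~\ref{thm:conn}(a)} & $\lambda2^k/k$, \ $\lambda<\ln2$ & connected by single flips\\
\textbf{Theorem~\ref{thm:barrier}(a)} & $\lambda2^k/k$, \ $\lambda<\lambda_2$ & no linear energy barrier\\
\midrule
\multicolumn{3}{l}{\emph{Obstructions}}\\
\cite{AC08} & $\ge(1+o_k(1))2^k\ln k/k$ & disconnected, linear barriers\\
\textbf{Theorem~\ref{thm:conn}(b)} & $\lambda2^k/k$, \ $\lambda>\ln2$ & disconnected\\
\textbf{Theorem~\ref{thm:barrier}(b)} & $\lambda2^k/k$, \ $\lambda>\lambda_2$ & linear barriers\\
\bottomrule
\end{tabular}
\caption{Connectivity in random $k$-SAT for large $k$. The range in~\cite{AC08} ends near the satisfiability threshold.}
\label{tab:comparison}
\end{table}

\subsection{Technical overview}

The constant $\ln2$ has a simple origin. There are $2^n$ assignments, and each has all its variables forced with probability about $(1-\ee^{-\lambda})^n$. The same balance gives the connectivity threshold $1/2$ for percolation on the cube~\cite{ES79}. The work is to show that no other obstruction appears earlier and that this one really occurs.

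\paragraph{Leaving an adversarial assignment.}
A property of all assignments needs failure probability below $2^{-n}$, and typical local behavior fails far more often than that. In Section~\ref{sec:safe} we therefore move a distance of order $n/k$ in many disjoint directions. Almost disjoint sets of clauses force variables at the different endpoints, so the failure probabilities multiply and some endpoint has many unforced variables. Repeating this lets us flip almost every variable of any prescribed set.

\paragraph{From few obstacles to none.}
To change a set $W$ freely, we need every clause not contained in $W$ to have a true literal outside $W$. The moves above leave a small linear number of exceptions. In Section~\ref{sec:clear} we give each exception several helper variables, add the helpers to $W$, and apply the same procedure to the larger set. Most helpers are then free, and flipping them divides the number of exceptions by a large constant. Each such reduction only doubles the work. The idea of protecting helpers recursively comes from Haxell's alternating trees~\cite{Hax95} and their algorithmic form~\cite{Ann18}. The final flips use the private-pair argument of~\cite[Section~7.3]{WYYZ26}.

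\paragraph{Frozen solutions.}
Just above $\ln2$, a constant fraction of the variables in a frozen solution have exactly one forcing clause. Changing a few clauses can then unfreeze everything, so an approximate second moment followed by concentration is not enough. In Section~\ref{sec:frozen} we obtain second moment ratio $1+o(1)$. We cancel low Fourier coefficients of the clause weights, as in~\cite{AP04} and~\cite[Appendix~A]{WYYZ26}, and we condition on the literal degrees, as in~\cite{COP16,DSS22}. A further choice of weights makes the forcing occurrences of each variable pairwise independent, so that no correction for short cycles is needed.

\paragraph{Energy barriers.}
A variable with one forcing clause can be flipped at the price of one violated clause, and the next flip can pass this violation on. Long chains of such flips cost almost no energy. This mechanism disappears when almost every variable has two forcing clauses, which gives the threshold $\lambda_2$ (Section~\ref{sec:barrier}).

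\section{Preliminaries}

\subsection{Notation and geometry}

Write $\Delta(x,y)$ for the set of variables on which $x$ and $y$ differ, and $\cH$ for the binary entropy function. Logarithms are natural. A clause lies \emph{inside} a set of variables if all its variables belong to the set. Otherwise it is \emph{external} to the set.

\begin{definition}[Views and states]
A \emph{view} is a vector $\xi\in\{0,1,*\}^n$ with at most $n/k$ stars. A literal on a starred variable is never true. A clause \emph{forces} $v$ in $\xi$ if $v$ carries its only true literal, and it is a \emph{blocker} of $\xi$ if it has no true literal. We write $x^{*W}$ for $x$ with the variables of $W$ starred, and $\xi\oplus H$ for $\xi$ with the variables of $H$ flipped.

A \emph{state} is a pair of views, and a single view $\xi$ is identified with $(\xi,\xi)$. A variable is \emph{common} if both views give it the same value in $\{0,1\}$. It is \emph{safe} if it is common and forced in neither view. A \emph{safe flip} flips a safe variable in both views.
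\end{definition}

The next facts are immediate from the definitions.

\begin{observation}\label{obs:views}
\textup{(i)} A safe flip creates no blocker in either view, and it removes every blocker that contains the flipped variable.
\textup{(ii)} A variable that is unstarred and unforced in a view remains unforced when some of the stars are given values.
\end{observation}

\subsection{Formula laws and solution counts}

In the \emph{Poisson model} the number of clauses is $\Pois(m)$. Disjoint families of potential clauses then contribute independent Poisson counts. A family that makes up a fraction $\vartheta$ of all ordered $k$-tuples of literals has mean count at most $(1+o(1))m\vartheta$. Conditioning on having exactly $m$ clauses multiplies probabilities and nonnegative expectations by at most $3\sqrt m$, so exponentially small bounds transfer to $\Phi$. For a Poisson variable $X$ with mean at most $a$ we use
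\begin{equation}\label{eq:tails}
 \Pr(X\ge2a+t)\le\ee^{-t},\qquad \Pr(X\ge t)\le(\ee a/t)^t .
\end{equation}

\begin{lemma}[Heavily forced assignments]\label{lem:first}
Let $j\in\{1,2\}$ and $0<p<1/2$. The expected number of assignments under which more than $(1-p)n$ variables have at least $j$ forcing clauses is at most
$3\sqrt m\exp\bigl(n[\ln2+\cH(p)+(1-p)\ln P_j]\bigr)$.
\end{lemma}
\begin{proof}
Under a fixed assignment, the forcing counts in the Poisson model are independent with mean $km/(2^kn)\le\lambda$. Take a union bound over the set of remaining variables.
\end{proof}

We use one result from~\cite{WYYZ26}. Their Lemma~2.8 states that, for large $k$ and $\alpha=m/n\le2^k(\ln2-1/\ln k)$, with probability at least $1-1/(2n)$ the number of solutions is at least $2^n(1-2^{-k})^m/(40n\exp(\alpha k^34^{-k}n))$. In our range this gives, with high probability,
\begin{equation}\label{eq:count}
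 \Phi\text{ has at least }\ee^{(\ln2-o_k(1))n}\text{ solutions}.
\end{equation}

\subsection{Sparsity and private variables}

Put $\sigma_0=4^{-20}$.

\begin{lemma}[Sparsity]\label{lem:sparse}
With high probability, the following hold for every nonempty $U\subseteq[n]$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $|U|\le\sigma_0n$ and $\vartheta\in\{1/4,3/4\}$, fewer than $2|U|/(\vartheta k)$ clauses have at least $\vartheta k$ variables in $U$. In particular, at most $3|U|/k$ clauses lie inside $U$.
\item If $|U|\le16^{-k}n$, fewer than $3|U|/2$ clauses have two or more variables in $U$, and at most $2^{-k}n$ clauses meet $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a=|U|=\sigma n$. A clause has at least $\vartheta k$ variables in $U$ with probability at most $2^k\sigma^{\vartheta k}$. The probability that (i) fails for some set of size $a$ is thus at most
\[
 (\ee/\sigma)^a\bigl(\ee\lambda4^k\sigma^{\vartheta k-1}\bigr)^{2a/(\vartheta k)}\le(4^9\sqrt\sigma)^a .
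\]
For the first claim in (ii) the corresponding bound is $(\ee/\sigma)^a(2\lambda k2^k\sigma)^{3a/2}$. In the stated ranges both bounds are at most $4^{-a}$, and both tend to zero for fixed $a$. So their sums over $a$ are $o(1)$.

A fixed set of at most $16^{-k}n$ variables meets at most $\lambda8^{-k}n$ clauses in expectation. It meets more than $2^{-k}n$ with probability at most $\exp(-2^{-k}n)$, and there are at most $\exp(\cH(16^{-k})n)$ such sets.
\end{proof}

From now on we assume the conclusions of Lemma~\ref{lem:sparse}. Call $W$ \emph{closed} if no external clause has at least $3k/4$ variables in $W$. The \emph{closure} $\cl(S)$ is obtained from $S$ by repeatedly adding all variables of such a clause. It is the smallest closed set containing $S$, so $\cl(\cl(S)\cup H)=\cl(S\cup H)$.

\begin{lemma}[Closure and private variables]\label{lem:hall}
\textup{(i)} If $|S|\le\sigma_0n/4$, then $|\cl(S)|\le3|S|$.

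\textup{(ii)} Let $W$ be closed, let $L\le k/8$, and let $\mathcal K$ be a family of clauses external to $W$ with $L|\mathcal K|\le\sigma_0n$. Then each clause of $\mathcal K$ can be given $L$ of its variables outside $W$, with no variable given twice.
\end{lemma}
\begin{proof}
(i) After $t$ steps the current set $U$ has at most $|S|+tk/4$ variables and contains $t$ clauses. As long as $|U|\le\sigma_0n$, we have $t\le8|U|/(3k)$ and hence $|U|\le3|S|$. A step adds fewer than $k$ variables, so $|U|$ never exceeds $\sigma_0n$.

(ii) Otherwise, by Hall's theorem, some $\mathcal K'\subseteq\mathcal K$ has fewer than $L|\mathcal K'|$ variables outside $W$. Call this set of variables $U$. Every clause of $\mathcal K'$ has more than $k/4$ variables in $U$, so $|\mathcal K'|<8|U|/k\le|U|/L$. This is a contradiction.
\end{proof}

The following counting argument is from~\cite[Section~7.3]{WYYZ26}.

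\begin{lemma}[Private pairs]\label{lem:pairs}
Let $\xi$ be a view and $F$ a set of unstarred variables. Let $\mathcal P$ be a family of clauses with pairwise disjoint sets $Q_C$, each consisting of at least two variables of $C$ whose literals are true in $\xi\oplus F$. Suppose that for every $F'\subseteq F$, each clause that forces a variable of $F\setminus F'$ in $\xi\oplus F'$ belongs to $\mathcal P$. Then $F$ can be flipped by safe flips, one per variable.
\end{lemma}
\begin{proof}
Suppose that $F'$ has been flipped and that $C$ forces $v\in F\setminus F'$. A variable of $Q_C$ outside $F\setminus F'$ would give $C$ a second true literal. So $Q_C\subseteq F\setminus F'$. By disjointness, at most half of the variables in $F\setminus F'$ are forced, and we flip one of the others.
\end{proof}

\section{Safe flips and sweeps}\label{sec:safe}

This section shows that a state with linearly many safe variables can be moved in almost any direction. All statements hold simultaneously for all states.

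\subsection{Short moves}

A \emph{conflict} in a view is a clause with exactly two true literals. Flipping a safe variable $v$ can make another safe variable $w$ forced only if some conflict has its true literals on $v$ and $w$.

\begin{lemma}[Greedy flips]\label{lem:greedy}
With high probability, for every view and every $U\subseteq[n]$, the number of conflicts with both true literals on $U$ is at most
\begin{equation}\label{eq:conflicts}
 3\lambda k|U|^2/n+2n .
\end{equation}
On this event, fix $p,T>0$ and let $k$ be sufficiently large. In any state, given a set $U$ of at least $pn$ safe variables, we can flip $\lceil Tn/k\rceil$ distinct variables of $U$ by successive safe flips.
\end{lemma}
\begin{proof}
A view has at most $(1+1/k)n$ literals that are not true. In the Poisson model, the mean number of such conflicts is therefore at most
\[
 (1+o(1))\,m\binom k2\Bigl(\frac{|U|}{2n}\Bigr)^2\Bigl(\frac{1+1/k}2\Bigr)^{k-2}\le\frac{3\lambda k|U|^2}{2n}.
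\]
Apply \eqref{eq:tails} with $t=2n$ and take a union bound over at most $6^n$ choices.

By \eqref{eq:conflicts}, some $v\in U$ is in conflict with at most $12\lambda k|U|/n+8n/|U|$ variables of $U$ in the two views together. Flip $v$, and delete $v$ and these variables from $U$. The remaining variables are still safe. While $|U|\ge p\ee^{-14\lambda T}n$ and $k$ is large, one step deletes at most a $13\lambda k/n$ fraction of $U$. This lower bound on $|U|$ therefore persists for $\lceil Tn/k\rceil$ steps.
\end{proof}

\subsection{Regaining safe variables}

Put $q=\ee^{-6\lambda}/4$.

\begin{lemma}[One good direction among many]\label{lem:refresh}
For every $\epsilon\in(0,1]$ there are constants $r,T$ such that, for large $k$, the following holds with high probability. Let $\Xi$ be any state and $A$ any set of at least $\epsilon n$ common variables. Let $H_1,\dots,H_r$ be disjoint sets of $h=\lceil Tn/k\rceil$ common variables each. Then, for some $i$, the state $\Xi\oplus H_i$ has at least $q|A|$ safe variables in $A$.
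\end{lemma}
\begin{proof}
Take $r=\lceil8/(q\epsilon)\rceil$. Fix $\Xi,A,H_1,\dots,H_r$ and work in the Poisson model. A potential clause has \emph{type} $(i,v)$ if $v$ is common and the clause forces $v$ in one of the views of $\Xi\oplus H_i$. The literal on $v$ is then true in both views, so a clause has at most one type for each $i$. The mean number of clauses of a given type is at most
\[
 2(1+o(1))\,m\,\frac k{2n}\Bigl(\frac{1+1/k}2\Bigr)^{k-1}\le6\lambda .
\]
Call a clause \emph{shared} if it has types for two different indices.

Suppose that a clause has types for $i$ and $i'\ne i$. Every variable of $H_i$ has opposite values in the states $\Xi\oplus H_i$ and $\Xi\oplus H_{i'}$. The clause has one true literal in a view of each state, so it contains at most two variables of $H_i$. Bound the indicator of this event by $\ee^{2-s}$, where $s$ counts the non-true literals on $H_i$. The mean number of shared clauses is then at most
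\[
 2r(1+o(1))\,m\,\frac k2\,\ee^2\Bigl(\frac{1+1/k-(1-\ee^{-1})T/k}2\Bigr)^{k-1}\le2r\lambda n\,\ee^{3-T/2}.
\]
By \eqref{eq:tails} we can choose $T$, independently of $k$, so that there are more than $q\epsilon n$ shared clauses with probability at most $\ee^{-4n}$.

The events that no unshared clause has type $(i,v)$ are independent over all pairs $(i,v)$, and each has probability at least $4q$. For fixed $i$, fewer than $2q|A|$ of these events with $v\in A$ occur with probability at most $\ee^{-q|A|/2}$. This happens for all $i$ with probability at most $\ee^{-rq\epsilon n/2}\le\ee^{-4n}$. Outside the two exceptional events, some $\Xi\oplus H_i$ has at least $2q|A|-q\epsilon n\ge q|A|$ safe variables in $A$.

For large $k$ there are at most $9^n2^n\binom nh^r\le20^n$ choices of the data. Since $20<\ee^4$, a union bound completes the proof.
\end{proof}

Fix $\epsilon$, and let $r,T,h$ be as in Lemma~\ref{lem:refresh}. Call a state \emph{mobile} if it has at least $q\epsilon n/2$ safe variables.

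\begin{lemma}[Step]\label{lem:step}
Let $U$ be a set of at least $q\epsilon n/4$ safe variables of a state $\Xi$. Let $\Xi^*$ be a state obtained from $\Xi$ by adding stars outside $U$, possibly none. Let $A$ be a set of at least $\epsilon n$ common variables of $\Xi^*$. In polynomial time we can find a set $H\subseteq U$ of size $h$ that can be flipped by safe flips in $\Xi$, such that $\Xi^*\oplus H$ has at least $q|A|$ safe variables in $A$.
\end{lemma}
\begin{proof}
Split $U$ into $r$ nearly equal parts. Lemma~\ref{lem:greedy} gives a set $H_i$ in each part. Apply Lemma~\ref{lem:refresh} to $\Xi^*$ and test the $r$ candidates.
\end{proof}

We use this lemma in particular to add stars without losing mobility. Suppose $\Xi$ is mobile and $\Xi^*$ has at least $n/2$ common variables. Let $U$ be the set of safe variables of $\Xi$ that receive no star, and let $A$ be the set of common variables of $\Xi^*$. For $\epsilon\le1/2$ and large $k$ the lemma applies, and $\Xi^*\oplus H$ is mobile. We call this a \emph{starring step}.

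\begin{lemma}[Sweep]\label{lem:sweep}
Let $A$ be a set of common variables of a mobile state. In polynomial time we can find a sequence of safe flips that ends in a mobile state and flips no variable twice. It flips all but fewer than $\epsilon n$ variables of $A$, and at most $h$ variables outside $A$.
\end{lemma}
\begin{proof}
Let $A_0=A$ and let $U_0$ be the set of safe variables. While $|A_t|\ge\epsilon n$, apply Lemma~\ref{lem:step} to $U_t$ and $A_t$, with no new stars, and flip the resulting set $H_t$. Put $A_{t+1}=A_t\setminus H_t$, and let $U_{t+1}$ be the set of safe variables in $A_{t+1}$. Then $|U_{t+1}|\ge q\epsilon n-h\ge q\epsilon n/2$, so the state is mobile and we can continue. For $t\ge1$ we have $H_t\subseteq A_t$, which gives the remaining claims.
\end{proof}

\section{Removing blockers}\label{sec:clear}

Fix an integer $L\ge4$ and a constant $\epsilon\le\min\{\sigma_0/3,1/(135L)\}$. Put
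\[
 b=9\epsilon n/k,\qquad b_j=b/(L-2)^j\quad(j\ge0).
\]

\begin{lemma}[One sweep leaves few blockers]\label{lem:base}
Suppose a mobile state has at most $2\epsilon n$ variables that are not common. After a sweep of all its common variables, each view has at most $b$ blockers.
\end{lemma}
\begin{proof}
By Observation~\ref{obs:views}(i), a remaining blocker contains no flipped variable. It therefore lies inside a fixed set of at most $3\epsilon n$ variables. Apply Lemma~\ref{lem:sparse}(i).
\end{proof}

The next lemma reduces this number geometrically. It will be used with $b_j<1$.

\begin{lemma}[Clearing]\label{lem:clear}
Let $j\ge0$ and $W=\cl(S)$, where
\begin{equation}\label{eq:budget}
 |S|+2L\sum_{i<j}b_i\le\frac n{3k}.
\end{equation}
Suppose the view $x^{*W}$ is mobile. There is a procedure $\mathsf{Clear}_j(S)$ that makes at most $(3\cdot2^j-2)n$ safe flips in $x^{*W}$ and ends in a mobile view with at most $b_j$ blockers external to $W$. It runs in time $2^j\operatorname{poly}(n)$.
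\end{lemma}
\begin{proof}
By Lemma~\ref{lem:hall}(i) and \eqref{eq:budget}, $|W|\le n/k$, so $x^{*W}$ is a view. The procedure $\mathsf{Clear}_0$ is the sweep of Lemma~\ref{lem:base}. The procedure $\mathsf{Clear}_{j+1}(S)$ is as follows, where $x$ always denotes the current assignment.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item Run $\mathsf{Clear}_j(S)$. Let $\mathcal K$ be the set of remaining blockers external to $W$, so $|\mathcal K|\le b_j$.
\item Using Lemma~\ref{lem:hall}(ii), give each clause of $\mathcal K$ its own $2L$ variables outside $W$. Let $H$ be the set of all these \emph{helpers}, and put $W'=\cl(S\cup H)$.
\item Make $x^{*W'}$ mobile by a starring step, and run $\mathsf{Clear}_j(S\cup H)$.
\item Flip variables of $W'\setminus W$ as described below.
\end{enumerate}
Both recursive calls satisfy \eqref{eq:budget}. By Observation~\ref{obs:views}(ii), all flips in step (3) are safe in $x^{*W}$. So every blocker of $x^{*W}$ external to $W$ still belongs to $\mathcal K$.

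\paragraph{Private variables.}
Let $\mathcal E$ be the set of blockers of $x^{*W'}$ external to $W'$, so $|\mathcal E|\le b_j$. Let $\mathcal I$ be the set of clauses inside $W'$ and external to $W$. There are at most $3|W'|/k$ of them. Since $W$ is closed, Lemma~\ref{lem:hall}(ii) gives each clause of $\mathcal I$ its own $2L$ variables in $W'\setminus W$. For clauses of $\mathcal K\setminus\mathcal I$ we use their helpers. Every clause of $\mathcal K\cup\mathcal I$ now has $2L$ variables in $W'\setminus W$, and no variable is used more than twice. By Hall's theorem, we can select $L$ \emph{private} variables for each clause so that no variable is used more than once.

\paragraph{Held variables.}
To \emph{secure} a clause, choose one variable of $W'\setminus W$ whose literal in it is true, if there is one, and declare that variable \emph{held}. First secure every clause of $\mathcal E$. Then, as long as some clause of $\mathcal K\cup\mathcal I$ that is not yet exceptional has at least $L-1$ held private variables, declare it \emph{exceptional} and secure it. If $X$ clauses become exceptional, then counting held variables gives $(L-1)X\le b_j+X$. Hence $X\le b_{j+1}$.

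\paragraph{The flips.}
Let $\mathcal P$ be the set of non-exceptional clauses in $\mathcal K\cup\mathcal I$. For $C\in\mathcal P$, let $Q_C$ be its set of private variables that are not held, so $|Q_C|\ge2$. Let $F$ consist of those variables in the sets $Q_C$ whose literal in $C$ is false.

We check the hypothesis of Lemma~\ref{lem:pairs} for the view $x^{*W}$. Suppose part of $F$ has been flipped and a clause $C$ forces a variable $v\in F$ that has not. Then $C$ has no true literal outside $W'$, so $C\in\mathcal E\cup\mathcal I$. The literal on $v$ has been true since before the securing. If $C$ had been secured, it would therefore have a held true literal as well, and held variables are not in $F$. This is impossible, so $C\in\mathcal P$.

Thus we can flip $F$ by safe flips. Afterwards every clause of $\mathcal P$ has a true literal outside $W$, so only exceptional clauses can be external blockers. The view $x^{*W'}$ did not change in step (4), so $x^{*W}$ is mobile by Observation~\ref{obs:views}(ii). The starring step and step (4) together use at most $2n$ flips. The bounds on length and time follow by induction.
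\end{proof}

\section{Frozen solutions}\label{sec:frozen}

This section constructs the obstructions for both thresholds.

\begin{proposition}[Frozen solutions]\label{prop:frozen}
Let $j\in\{1,2\}$ and $0<\delta<\eta_j$. For large $k$, with high probability there is a set $B$ of at most $16^{-k}n$ variables with the following property. In at least $\ee^{(\eta_j-\delta)n}$ solutions, every variable outside $B$ is forced by at least $j$ clauses that avoid $B$.
\end{proposition}

In this section, constants $C$ depend only on $\lambda$ and $\delta$.

\subsection{Removing irregular variables}

Let $\bar d=km/(2n)\sim\lambda2^{k-1}$ be the mean number of occurrences of a literal. Initially, let $B$ contain the variables that have a literal whose number of occurrences differs from $\bar d$ by more than $\bar d/(2k)$. The expected size of this set is at most $4n\exp(-\bar d/(12k^2))$. By the bounded differences inequality, its size is at most $16^{-k}n/3$ with high probability. Now repeatedly add to $B$ any variable that has a literal with fewer than $(1-1/k)\bar d$ occurrences in clauses avoiding $B$.

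Suppose $|B|$ reached $\lfloor16^{-k}n\rfloor$. Then at least half of its variables were added in the second phase. Each of them occurs in at least $\bar d/(2k)$ clauses together with an earlier variable of $B$. So at least $|B|\bar d/(4k^2)$ clauses have two variables in $B$, contrary to Lemma~\ref{lem:sparse}(ii).

Let $\Psi$ be the set of clauses that meet the final set $B$. By Lemmas~\ref{lem:sparse}(ii) and~\ref{lem:hall}(ii), with high probability the data are \emph{admissible}: $|B|\le16^{-k}n$, $|\Psi|\le2^{-k}n$, and the clauses of $\Psi$ have pairwise disjoint pairs of private variables. The remaining $m'=m-|\Psi|$ clauses have $N=km'$ slots. Each literal $\ell$ on a variable outside $B$ has $d_\ell$ occurrences in them, where $|d_\ell-\bar d|\le\bar d/k$.

We now pass to the model in which all $km$ slots hold independent uniform literals. In that model, no clause repeats a variable with probability bounded away from zero, and conditioning on this event gives $\Phi$. It therefore suffices to prove the conclusion in the new model, with probability $1-o(1)$ conditionally on any admissible $(B,\Psi,(d_\ell))$. Rearranging the literals among the $N$ remaining slots does not affect the construction of $B$. So, under this conditioning, the $N$ occurrences are placed in the $N$ slots by a uniformly random bijection.

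\subsection{Choice of weights}

We color a slot or an occurrence \emph{yellow} ($\yel$) if its literal is false, \emph{red} ($\red$) if it is the only true literal of its clause, and \emph{blue} otherwise. We define one law for the colors in a clause and another for the colors of the occurrences.

\paragraph{The number of red occurrences.}
We need a law $R$ with support $\{j,\dots,K\}$, for some constant $K\ge j+2$, such that
\begin{equation}\label{eq:R}
 \E[R(R-1)]=(\E R)^2,\qquad \KL(R\,\|\,\Pois(\lambda))\le-\ln P_j+\delta/4 .
\end{equation}
Start with $\Pois(\lambda)$ conditioned on $\{j,\dots,K\}$. As $K\to\infty$, its relative entropy tends to $-\ln P_j$. Also $\E[R(R-1)]-(\E R)^2$ tends to $\lambda^2(P_j-P_{j-1}^2)/P_j^2$, where $P_0=1$. This limit is negative, since $P_1<1$ and $P_2<P_1^2$. Mixing in a point mass at $K$ with a suitable weight $O(K^{-2})$ makes the difference zero and increases the relative entropy by $O(\ln K/K)$. So \eqref{eq:R} holds for large $K$. Put $\kappa=\E R/\lambda$.

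\paragraph{Clauses.}
On truth patterns in $\{\pm1\}^k$, let $\psi$ equal $-c_0$ at the all-false pattern, $\kappa-1$ at patterns with one true literal, and zero elsewhere. Let $\psi_{\le2}$ be its Fourier projection onto degrees at most two. For bounded $c_0$ we have $\|\psi_{\le2}\|_\infty\le Ck^32^{-k}$. We can therefore choose $c_0=1+o_k(1)$ so that
\[
 \widetilde w=1+\psi-\psi_{\le2}
\]
vanishes at the all-false pattern. Then $\widetilde w$ is a probability density under which the $k$ truth values are fair and pairwise independent. Let $\nu$ be the induced law of the coloring of a clause. Each slot has the same marginal law $\pi$, which gives red, blue and yellow the probabilities
\[
 \beta,\qquad \tfrac12-\beta,\qquad\tfrac12,\qquad\text{where }\beta=(\kappa+o_k(1))2^{-k}.
\]
Put $w=\nu/\pi^{\otimes k}$. Call a coloring of a clause \emph{plain} if it has no red slot and at least two blue slots. Then
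\begin{equation}\label{eq:w}
 w=\begin{cases}
 1+O(k^32^{-k})&\text{on plain colorings},\\
 2^{k-1}&\text{if one slot is red and all others are yellow},\\
 0&\text{otherwise}.
 \end{cases}
\end{equation}

\paragraph{Variables.}
We have $2\beta d_\ell=\E R+o_k(1)$. By \eqref{eq:R}, changing the masses of $R$ at $j,j+1,j+2$ by $o_k(1)$ gives a law $R_\ell$ with
\[
 \E R_\ell=2\beta d_\ell,\qquad \E[R_\ell(R_\ell-1)]=4\beta^2d_\ell(d_\ell-1).
\]
Define a law $\mu$ on pairs $\sigma=(x,\text{coloring of the occurrences})$ as follows. Choose $x$ uniformly among the assignments in which each clause of $\Psi$ has exactly one true literal on its private pair. Color all false occurrences yellow. Independently for each true literal $\ell$, color a uniform subset of its occurrences red, with size drawn from $R_\ell$, and color the others blue.

Under $\mu$ each occurrence has marginal law $\pi$. Given $x$, the red indicators of the true occurrences are pairwise independent with mean $2\beta$. Moreover, $\mu$ is a product over \emph{blocks} of one or two variables.

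\begin{lemma}[Entropy]\label{lem:entropy}
For large $k$, the Shannon entropy of $\mu$ satisfies $\Ent(\mu)-m'\KL(\nu\|\pi^{\otimes k})\ge(\eta_j-\delta/3)n$.
\end{lemma}
\begin{proof}
The red subset of a true literal $\ell$ has entropy $d_\ell\cH(2\beta)-\KL(R_\ell\|\operatorname{Bin}(d_\ell,2\beta))$. Each literal is true with probability $1/2$, so
\[
 \Ent(\mu)=n\ln2+\tfrac N2\cH(2\beta)-n\KL(R\|\Pois(\lambda\kappa))+o_k(1)n.
\]
The coloring of a clause is a function of its truth pattern. Averaging over uniform patterns, we get
\[
 m'\KL(\nu\|\pi^{\otimes k})=\tfrac N2\cH(2\beta)+m'\E[\widetilde w\ln\widetilde w-\widetilde w+1]
 =\tfrac N2\cH(2\beta)+n\lambda(\kappa\ln\kappa-\kappa+1)+o_k(1)n .
\]
The difference is $n[\ln2-\KL(R\|\Pois(\lambda))+o_k(1)]$. Now use \eqref{eq:R}.
\end{proof}

\subsection{The two moments}

Given the placement, let $\Pi(\sigma)$ be the product of $w$ over the $m'$ clauses. If $\mu(\sigma)\Pi(\sigma)>0$, then $x$ is a solution of the kind required in Proposition~\ref{prop:frozen}, and $x$ determines $\sigma$. For a constant $M$, let $Z$ be the sum of $\mu(\sigma)\Pi(\sigma)$ over all $\sigma$ such that
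\begin{enumerate}[label=\textup{(Z\arabic*)}]
\item each color count is within $M\sqrt n$ of its mean under $\mu$, and
\item $\mu(\sigma)\Pi(\sigma)\le\ee^{-(\eta_j-\delta/2)n}$.
\end{enumerate}
If $Z\ge1/2$, then (Z2) gives the required number of solutions.

Let $\sigma,\sigma'$ be two colorings, and let $\rho$ be the empirical distribution of their $N$ color pairs. Averaging over the placement gives
\[
 g(\rho):=\E[\Pi(\sigma)\Pi(\sigma')]=\frac{\Pr_{\nu\otimes\nu}(\rho)}{\Pr_{\pi\otimes\pi}(\rho)}.
\]
The numerator is the probability that $m'$ independent clauses with law $\nu\otimes\nu$ have empirical distribution $\rho$. The denominator is the same probability for $N$ independent slots with law $\pi\otimes\pi$. The analogous ratio for one coloring is $g_1=\E\Pi(\sigma)$.

We use the local limit theorem for lattice distributions~\cite[Section~22]{BR76}. Let $S_t$ be a sum of $t$ i.i.d.\ bounded vectors in $\mathbb Z^d$ with covariance $\Sigma$, and suppose that the differences of points in their support generate $\mathbb Z^d$. Then
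\[
 \sup_z\bigl|t^{d/2}\Pr(S_t=z)-\varphi_\Sigma((z-\E S_t)/\sqrt t)\bigr|\to0,
\]
where $\varphi_\Sigma$ is the centered Gaussian density. The resulting bound $\Pr(S_t=z)=O(t^{-d/2})$ is uniform over laws with a fixed support and atoms bounded below.

The theorem applies to $\nu\otimes\nu$ with $d=8$. Indeed, recoloring one slot of a pair of plain colorings generates all differences among the four color pairs without red. Each of the five other color pairs occurs exactly once in some pair of clause colorings that has no other red entry. In the same way, it applies to $\nu$ with $d=2$.

On colors, let $s=-1$ on yellow and $s=1$ otherwise, and let $u=\ind_{\red}/\beta-(1+s)$. The functions $1,s,u$ are orthogonal under $\pi$, and $\pi(u^2)=1/\beta-2$.

\begin{lemma}[Gaussian window]\label{lem:gauss}
Every sequence of admissible data has a subsequence along which $g(\rho)$ under $\mu\otimes\mu$, and $g_1$ under $\mu$, converge in distribution to random variables of mean one.
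\end{lemma}
\begin{proof}
Let $Y\in\mathbb R^8$ have coordinates $\sqrt N\rho(f\otimes f')$, where $(f,f')\ne(1,1)$ ranges over $\{1,s,u\}^2$ and $u$ is normalized to variance one. Write $Y=(Y_s,Y_u)$, where $Y_s$ consists of the three coordinates that do not involve $u$. By the local limit theorem, $g(\rho)=\varphi_\Sigma(Y)/\varphi_I(Y)+o(1)$ uniformly for bounded $Y$. Here $\Sigma$ is the covariance of $Y$ under $\nu\otimes\nu$. The truth values in a clause are pairwise independent, so the block of $\Sigma$ corresponding to $Y_s$ is the identity.

Under $\mu\otimes\mu$, the vector $Y$ is a normalized sum of independent, bounded, centered block contributions. Along a subsequence it therefore has a Gaussian limit. For distinct occurrences $e,e'$ and $f\in\{1,s,u\}$ we have $\E_\mu[u(\sigma_e)f(\sigma_{e'})]=0$, by the construction of $\mu$. Hence, in the limit, $Y_u$ is a standard Gaussian vector independent of $Y_s$. Integrating $\varphi_\Sigma(Y)/\varphi_I(Y)$ over $Y_u$ leaves the ratio of the two marginal densities at $Y_s$, which is one. The proof for $g_1$ is the same in $\mathbb R^2$.
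\end{proof}

Fix $\delta_0\in(0,1/2)$ with $\cH(\delta_0)<\eta_j/2$. Let $\mathcal G$ be the event that $\sigma$ and $\sigma'$ both satisfy (Z1) and $|\Delta(x,x')|>\delta_0n$.

\begin{lemma}[Tails]\label{lem:ui}
For large $k$ and fixed $M$, the variables $g(\rho)\ind_{\mathcal G}$ are uniformly integrable under $\mu\otimes\mu$.
\end{lemma}
\begin{proof}
Put
\[
 \theta=\rho(s\otimes s),\quad a=\rho(u\otimes s),\quad a'=\rho(s\otimes u),\quad c=\beta\rho(u\otimes u),\quad X=|\theta|+|a|+|a'|+|c|.
\]
Each of $\theta,a,a',c$ is a sum of independent centered block contributions bounded by $C/n$. Suppose a variable has $r_{12}\le K$ occurrences that are red in both colorings. It contributes $r_{12}/(N\beta)+O(1/N)$ to $c$, and $\E r_{12}^2\le C\beta$. The inequalities of Hoeffding and Bernstein give
\begin{equation}\label{eq:conc}
 \Pr(|\theta|+|a|+|a'|\ge t)\le6\ee^{-nt^2/C},\qquad \Pr(|c|\ge t)\le2\ee^{-nt^2/(C(\beta+t))}.
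\end{equation}

For a nonnegative vector $\phi$ indexed by color pairs, let $F(\phi)$ be the sum of $\phi^{\otimes k}\cdot(w\otimes w)$ over all pairs of colorings of one clause. Expand $F(\phi)^{m'}$ and keep the terms with empirical distribution $\rho$. The standard lower bound on a multinomial coefficient gives
\begin{equation}\label{eq:tilt}
 g(\rho)\le(N+1)^9F(\phi)^{m'}\prod_{z:\rho_z>0}(\rho_z/\phi_z)^{N\rho_z}.
\end{equation}

\paragraph{The range $X>k^{-10}$.}
On $\mathcal G$ the marginals of $\rho$ tend to $\pi$. The degrees are nearly equal, so $4\rho_{\yel\yel}=1+\theta+o(1)\le2-\delta_0$. Put $\zeta=(2-\delta_0)^k$. With $w,w'$ the weights of two colorings drawn from $\rho^{\otimes k}$,
\[
 F(\rho)=1+o(1)+\E[(w-1)(w'-1)].
\]
By \eqref{eq:w} we have $\E|w-1|\le Ck^32^{-k}$, so the pairs in which some coloring is plain contribute at most $Ck^64^{-k}$. On the other pairs we use $(w-1)(w'-1)\le1+ww'$. A coloring that is not plain has a red slot or at most one true slot. The probability that neither coloring is plain is therefore at most
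\[
 k\rho_{\red\red}+Ck^24^{-k}+k^2\rho_{\yel\yel}^{k-2}.
\]
The contribution of $ww'$ on these pairs is
\[
 4^{k-1}\bigl(k\rho_{\red\red}\rho_{\yel\yel}^{k-1}+k(k-1)\rho_{\red\yel}\rho_{\yel\red}\rho_{\yel\yel}^{k-2}\bigr)\le k\rho_{\red\red}\zeta+Ck^24^{-k}\zeta .
\]
Its first term is the only term of $F(\rho)$ that involves $\rho_{\red\red}$. Let $\phi$ agree with $\rho$ except that $\phi_{\red\red}=\rho_{\red\red}/\zeta$. Then $F(\phi)\le1+2k\rho_{\red\red}+Ck^64^{-k}\zeta+o(1)$, and \eqref{eq:tilt} gives
\[
 g(\rho)\le(\ee^2\zeta)^{N\rho_{\red\red}}\exp\bigl(Ck^5(1-\delta_0/2)^kn+o(n)\bigr).
\]

Choose $p_0>1$ with $(2-\delta_0)^{p_0}\le2-\delta_0/2$. Given $x$ and $x'$, the counts $r_{12}$ are independent over the variables, and $\E z^{r_{12}}\le(1+2zK/\bar d)^K$ for $z\ge1$. Hence
\[
 \E(\ee^2\zeta)^{p_0N\rho_{\red\red}}\le\exp\bigl(Cn(1-\delta_0/4)^k\bigr).
\]
By \eqref{eq:conc}, $\Pr(X>k^{-10})\le8\exp(-n/(Ck^{20}))$. For large $k$, H\"older's inequality now shows that $\E[g(\rho);\mathcal G,X>k^{-10}]$ is exponentially small in $n$.

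\paragraph{The range $X\le k^{-10}$.}
Expand $w=\sum_f\widehat w(f)f$ over products $f=f_1\otimes\dots\otimes f_k$ with $f_i\in\{1,s,u\}$, where $\widehat w(f)=\nu(f)/\pi^{\otimes k}(f^2)$. The constant coefficient is one. Coefficients with exactly one nonconstant factor vanish, because $\nu$ has marginals $\pi$. If $f$ has $i\ge1$ factors $u$, then $|\nu(f)|\le2^i+1$, so $|\widehat w(f)|\le(C\beta)^i$. The remaining nonconstant coefficients are Fourier coefficients of $\widetilde w$, and they are at most $Ck\beta$ in absolute value. We have
\[
 F(\rho)=\sum_{f,f'}\widehat w(f)\widehat w(f')\prod_{i=1}^k\rho(f_i\otimes f_i').
\]
Every nonzero term other than the constant involves at least two slots. By (Z1), a factor $\rho(f_i\otimes f'_i)$ in which exactly one function is constant is $O_{k,M}(n^{-1/2})$. Terms containing such a factor sum to $O_{k,M}(1/n+X/\sqrt n)$.

Any other nonconstant term has $i\ge2$ factors from $\{\theta,a,a',c/\beta\}$, and there are at most $(4k)^i$ such terms. The term is at most $C^i\beta|c|X^{i-1}$ if $c/\beta$ occurs, and at most $Ck^2\beta^2X^i$ if it does not. Since $m'\le Cn/(k\beta)$, it follows that
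\[
 \Lambda:=m'\ln F(\rho)\le O_{k,M}(1+\sqrt nX)+Cn\bigl(k|c|X+k^3\beta X^2\bigr)
 \le O_{k,M}(1)+Cn\bigl(X^2/k+k^3c^2\bigr).
\]
For $t\le k^{-10}$, the second bound in \eqref{eq:conc} is at most $2\exp(-k^{10}nt^2/C)$. So \eqref{eq:conc} and the Cauchy--Schwarz inequality give $\E[\ee^{4\Lambda};\mathcal G,X\le k^{-10}]=O_{k,M}(1)$.

It remains to remove the polynomial factor in \eqref{eq:tilt}. Let $\nu_\rho$ be the law on pairs of clause colorings proportional to $\rho^{\otimes k}\cdot(w\otimes w)$. Then, exactly,
\[
 g(\rho)=\ee^\Lambda\,\Pr\nolimits_{\nu_\rho}(\rho)/\Pr\nolimits_{\rho}(\rho).
\]
In a small fixed neighborhood of $\pi\otimes\pi$, the local limit theorem bounds $\Pr_{\nu_\rho}(\rho)$ by $O_k(N^{-4})$, and Stirling's formula gives $\Pr_\rho(\rho)=\Omega_k(N^{-4})$. So $g(\rho)=O_k(\ee^\Lambda)$ there. The complement of this neighborhood has exponentially small probability, and on it $g(\rho)\le(N+1)^9\ee^\Lambda$. Hence $\E[g(\rho)^2;\mathcal G,X\le k^{-10}]$ is bounded.
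\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:frozen}]
It suffices to prove that $\Pr(Z\ge1/2)$ is close to one, for large $M$, along each subsequence given by Lemma~\ref{lem:gauss}.

Weight the placement by $\Pi(\sigma)$. The clause colorings then have law $\nu^{\otimes m'}$ conditioned on the color counts of $\sigma$. Under (Z1), this conditioning event has probability $\Omega(1/n)$, and $g_1$ is bounded. By Hoeffding's inequality,
\[
 \ln(\mu(\sigma)\Pi(\sigma))=-\Ent(\mu)+m'\KL(\nu\|\pi^{\otimes k})+o(n)
\]
outside a set of expected total weight $o(1)$. By Lemma~\ref{lem:entropy}, condition (Z2) therefore changes $\E Z$ by only $o(1)$. Condition (Z1) holds with $\mu$-probability $1-o_M(1)$, where $o_M(1)\to0$ as $M\to\infty$. Lemma~\ref{lem:gauss} now gives $\liminf\E Z\ge1-o_M(1)$.

By (Z2), pairs with $|\Delta(x,x')|\le\delta_0n$ contribute at most $\E Z\cdot\ee^{(\cH(\delta_0)-\eta_j+\delta/2)n}=o(1)$ to $\E Z^2$. The other pairs contribute at most $\E[g(\rho)\ind_{\mathcal G}]$, which is at most $1+o(1)$ by Lemmas~\ref{lem:gauss} and~\ref{lem:ui}. Thus $\limsup\E(Z-1)^2\le o_M(1)$, and Chebyshev's inequality completes the proof.
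\end{proof}

\section{Proof of the connectivity threshold}

\subsection{Descent to a common solution}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
Choose $L\ge4$ with $\ln2/\ln(L-2)\le\delta/2$, and put $\epsilon=\min\{p/4,\sigma_0/3,1/(135L)\}$. Assume the conclusions of Lemmas~\ref{lem:sparse}, \ref{lem:greedy} and~\ref{lem:refresh}. The rest of the proof is deterministic.

We modify $x$ and $y$, and $D$ always denotes the current set $\Delta(x,y)$. A safe flip in a state whose views are starred versions of $x$ and $y$ is applied to both assignments. By Observation~\ref{obs:views}(ii), it is a descending step for both.

\paragraph{Stage 1: reaching distance $2\epsilon n$.}
The single view $x$ is mobile. Sweep the set $D$ in this view, leaving $y$ fixed. Afterwards $|D|\le\epsilon n+h$. Let $A$ be the set of variables outside $D$ that are unforced under $y$. Then $|A|\ge pn-\epsilon n-h\ge\epsilon n$. Apply Lemma~\ref{lem:step} to the view $x$, its safe variables, and $A$. Now at least $q\epsilon n-h$ variables are common and unforced under both $x$ and $y$. So the state $(x,y)$ is mobile, and $|D|\le\epsilon n+2h\le2\epsilon n$.

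\paragraph{Stage 2: reaching distance $b$.}
While $|D|>b$, choose $Q\subseteq D$ of size $\min\{|D|,\lfloor n/k\rfloor\}$. Make the state $(x^{*Q},y)$ mobile by a starring step, and sweep its common variables. These flips do not change $D$. By Lemma~\ref{lem:base}, the view $x^{*Q}$ now has at most $b$ blockers.

For each blocker that $x$ satisfies, hold one variable carrying a true literal. Flip the other variables of $Q$, in $x$ only. These steps are descending. Indeed, a satisfied clause has a true literal outside $Q$, or on a held variable, or on a variable that has already been flipped. By Observation~\ref{obs:views}(ii), the state $(x,y)$ is still mobile.

One round either makes $|D|\le b$ or decreases $|D|$ by at least $\lfloor n/k\rfloor-b\ge n/(2k)$. So there are at most $k$ rounds, each with at most $3n$ flips per assignment.

\paragraph{Stage 3: meeting.}
Let $W=\cl(D)$, so that $x^{*W}=y^{*W}$. Make this view mobile by a starring step. Let $J=\lceil\ln n/\ln(L-2)\rceil$, so $b_J<1$. Condition \eqref{eq:budget} holds for $S=D$ and $j=J$, because
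\[
 |D|+2L\sum_{i<J}b_i\le5Lb\le\frac n{3k}.
\]
Run $\mathsf{Clear}_J(D)$. Afterwards every clause external to $W$ has a true literal outside $W$.

By Lemma~\ref{lem:hall}(ii), applied with the empty closed set, the clauses inside $W$ have disjoint pairs of private variables. Let $z$ be obtained from $x$ by making all these private literals true. Then $z$ is a solution, and it agrees with $x$ and $y$ outside $W$. While only variables of $W$ change, no external clause can force a variable of $W$. So Lemma~\ref{lem:pairs} gives descending paths from $x$ to $z$ and from $y$ to $z$.

The total number of flips is $O(kn+2^Jn)=O_k(n^{1+\delta/2})$, which is at most $n^{1+\delta}$ for large $n$. Every step uses only clause scans, closures and bipartite matchings, so the running time is polynomial.
\end{proof}

\subsection{Counting components}

\begin{proof}[Proof of Theorem~\ref{thm:conn}]
(a) Here $\eta_1<0$. By Lemma~\ref{lem:first}, for a small constant $p$, with high probability every assignment has at least $pn$ unforced variables. So Theorem~\ref{thm:descent} applies to all pairs. A descending path that starts at a solution of a subformula consists of solutions of that subformula. Joining the two paths at their common endpoint proves all the claims.

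(b) We may assume that $3\delta<\min\{\eta_1,\ln2-\eta_1\}$. Choose $p\le\delta$ so small that the bracket in Lemma~\ref{lem:first} is at most $\eta_1+\delta/2$. By Theorem~\ref{thm:descent}, all solutions with at least $pn$ unforced variables lie in one component. By Markov's inequality, with high probability there are at most $\ee^{(\eta_1+3\delta/4)n}$ other solutions. By \eqref{eq:count}, that component is the largest. This proves both upper bounds.

For the lower bounds, apply Proposition~\ref{prop:frozen} with $j=1$ and $\delta/2$. On a satisfying path from one of its solutions, no variable outside $B$ can be flipped: the first such flip would violate a forcing clause that avoids $B$. The component of such a solution therefore has at most $2^{|B|}$ elements and is not the largest. There are at least $\ee^{(\eta_1-\delta/2)n}2^{-|B|}\ge\ee^{(\eta_1-\delta)n}$ such components.
\end{proof}

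\section{Proof of the energy-barrier threshold}\label{sec:barrier}

We first extend Lemma~\ref{lem:greedy} to variables with one forcing clause.

\begin{lemma}[Chains of flips]\label{lem:chains}
Fix $p,T>0$ and let $k$ be sufficiently large. For every $\gamma>0$, the following holds with high probability. Let $x$ be any assignment, and let $U$ be a set of at least $pn$ variables, each forced by at most one clause. Then we can flip $\lceil Tn/k\rceil$ distinct variables of $U$, one at a time, keeping the energy at most $E(x)+\gamma n$.
\end{lemma}
\begin{proof}
Put $\ell=\lceil1/\gamma\rceil$ and $p'=p\ee^{-14\lambda T}/2$. Consider cycles with at most $\ell$ variables in the variable--clause incidence graph. The expected number of variables on such cycles is $O_{k,\ell}(1)$. With high probability there are $o(n)$ of them, and we delete them from $U$.

For a fixed assignment and a fixed set of at least $p'n/5$ variables, the mean number of forcing clauses that avoid the set is at most $2\lambda n\ee^{-p'k/5}$. By \eqref{eq:tails} and a union bound over $4^n$ choices, with high probability this number is always at most $n/\sqrt k$. We also assume \eqref{eq:conflicts}.

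Suppose that $|U|\ge p'n$ and that each $v\in U$ has at most one forcing clause $C_v$ under the current assignment. By \eqref{eq:conflicts}, at least half of the variables of $U$ are in conflict with at most $12\lambda k|U|/n+8n/|U|$ variables of $U$. Let $U'$ be the set of these variables. Repeatedly delete from $U'$ a forced variable $v$ such that $C_v$ contains no other remaining variable. If half of $U'$ were deleted, more than $n/\sqrt k$ forcing clauses would avoid the remaining half. So the process stops at a nonempty set $U''$.

Start at any $v_1\in U''$, and choose $v_{i+1}\in U''$ different from $v_i$ in the clause $C_{v_i}$. Stop at an unforced variable, or after $\ell$ variables, or when the required total number of flips is reached. No variable of $U$ lies on a short cycle. Hence the $v_i$ are distinct, and a clause contains two of them only if it is some $C_{v_i}$ and the two are $v_i$ and $v_{i+1}$. Flip them in order. After $v_1,\dots,v_i$ have been flipped, the only clause newly violated by this chain is $C_{v_i}$, if it exists.

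A variable outside the chain gains a forcing clause only if it was in conflict with some $v_i$. Delete these variables and the chain from $U$. For large $k$ this removes at most a $13\lambda k/n$ fraction of $U$ per flip. So $|U|\ge p'n$ throughout, and we can keep adding chains. A chain leaves a violated clause only if it has length $\ell$ or is the last one. The energy therefore never rises by more than $\lceil Tn/k\rceil/\ell+2\le\gamma n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
(a) Here $\eta_2<0$. By Lemma~\ref{lem:first}, for a small constant $p$, with high probability every assignment $x$ has at least $pn$ variables that are forced by at most one clause. Take $r$ and $T$ from Lemma~\ref{lem:refresh} with $\epsilon=1$. Split these variables into $r$ nearly equal parts and apply Lemma~\ref{lem:chains} to each part separately. This gives disjoint sets $H_1,\dots,H_r$ such that each $x\oplus H_i$ can be reached from $x$ with energy at most $E(x)+\gamma n$.

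By Lemma~\ref{lem:refresh} with $A=[n]$, some $x\oplus H_i$ has at least $qn$ unforced variables. Do the same for $y$. By Theorem~\ref{thm:descent}, the two resulting assignments descend to a common solution, and the energy does not increase along a descending path.

(b) Here $\eta_2>0$. Let $x$ be a solution given by Proposition~\ref{prop:frozen} with $j=2$. At most $2^{|B|}\exp(\cH(16^{-k})n)$ assignments differ from $x$ on at most $16^{-k}n$ variables outside $B$. By \eqref{eq:count}, some solution $y$ is not among them.

On any path from $x$ to $y$ there is an assignment $z$ for which $S=\Delta(x,z)\setminus B$ has size exactly $\lfloor16^{-k}n\rfloor$. Under $x$, at least $2|S|$ clauses that avoid $B$ force a variable of $S$. Such a clause is violated by $z$ unless it contains a second variable of $S$. By Lemma~\ref{lem:sparse}(ii), fewer than $3|S|/2$ clauses do so. Hence $E(z)>|S|/2\ge16^{-k}n/3$.
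\end{proof}

\section*{AI methodology}
An AI system produced the results and the text of this paper. No proof depends on numerical computation.

\end{document}
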